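# Global non-positive curvature of the space of positive Lagrangians in flat Calabi–Yau manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Solomon proved that an exact isotopy class $\mathcal O$ of positive Lagrangians has non-positive sectional curvature. We prove a global form of this theorem, in every dimension, for the class of a totally geodesic Lagrangian in a flat Calabi–Yau manifold. The Riemannian distance is nondegenerate on all of $\mathcal O$, and $\mathcal O$ injects into a CAT(0) space by a map that preserves lengths and geodesics. Hence smooth geodesics are unique and globally minimizing. We also show that the special Lagrangian minimizes Solomon's functional. The Lagrangians need not be graphs, and no uniform bound on their phases is assumed.

## 1. Introduction

Let $(X,\omega,J,\Omega)$ be an almost Calabi–Yau manifold of complex dimension $n$. An oriented Lagrangian $\Gamma$ is *positive* if $\operatorname{Re}\Omega|_\Gamma>0$. Its phase is $\theta=\arg\Omega|_\Gamma\in(-\frac\pi2,\frac\pi2)$.

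Fix a closed connected embedded positive Lagrangian $\Gamma_*$. Let $\mathcal O$ consist of the Lagrangians joined to $\Gamma_*$ by an exact isotopy through positive ones. Tangent vectors at $\Gamma$ are functions $h$ with $\int_\Gamma h\operatorname{Re}\Omega=0$, and Solomon's metric is $\|h\|^2=\int_\Gamma h^2\operatorname{Re}\Omega$.

Let $d$ be the induced path pseudo-distance, and let $d_1$ be the one induced by $\int_\Gamma|h|\operatorname{Re}\Omega$. Then $d_1\le\sqrt V\,d$, where $V=\int_\Gamma\operatorname{Re}\Omega$. Solomon's functional $\mathcal C$ is defined locally by $d\mathcal C(h)=\int_\Gamma h\operatorname{Im}\Omega$ [S1].

**Previous results.** The main theorem of [S2] computes the curvature of $\mathcal O$ and shows that it is non-positive. That paper proposes to prove next that $d$ is a metric of non-positive curvature in the sense of Alexandrov, using an existence theory for geodesics. Only partial existence results are known [RS, SYu1, SYu2].

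Nondegeneracy of $d$ is stated as an open question by Solomon and Yavetz [SYa]. The difficulty is that regions where $\cos\theta$ is small can move at almost no cost. The best results I know restrict the competing paths:

- Solomon and Yavetz [SYa] prove nondegeneracy of the path metric of the subspace $\mathcal O^\epsilon$ on which $|\tan\theta|<1/\epsilon$. They assume that $X$ is compact and that $[\omega]\in H^2(X,\Gamma_*;\mathbb R)$ is proportional to a rational class.
- Solomon and Yuval [SYu1] prove it for the subspace of $O(n)$-invariant spheres in $A_m$ Milnor fibers.

Li [Li] shows that special Lagrangians minimize $\mathcal C$ under transversality and positivity hypotheses on holomorphic discs. Alexandrov non-positivity is known for two analogous spaces: Kähler metrics [CC], and almost calibrated $(1,1)$-forms of hypercritical phase [CCL].

**Theorem 1.** *Let $X$ be a complete flat Kähler manifold with parallel $\Omega$, and let $\Gamma_*$ be totally geodesic. For example, $\Gamma_*$ may be any positive affine Lagrangian torus in a flat complex torus or in $(\mathbb C^*)^n$.*

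*(a) Both $d_1$ and $d$ are metrics on all of $\mathcal O$.*

*(b) There are a complete CAT(0) space $\mathcal Y$ and an injective map $\iota:\mathcal O\to\mathcal Y$ that preserves the length of every smooth path and sends every smooth geodesic to a minimizing geodesic.*

*(c) The functional $\mathcal C$ is single-valued, and for all $\Gamma_0,\Gamma_1\in\mathcal O$,*
$$\mathcal C(\Gamma_1)-\mathcal C(\Gamma_0)\le\tfrac12\operatorname{osc}_{\Gamma_1}(\tan\theta)\;d_1(\Gamma_0,\Gamma_1).$$
*In particular, $\Gamma_*$ is a global minimizer of $\mathcal C$.*

By (b), $d_{\mathcal Y}(\iota\,\cdot,\iota\,\cdot)\le d$, with equality for pairs joined by a smooth geodesic. This gives the following.

**Corollary 2.** *In this setting, every smooth geodesic $(\Gamma_t)_{t\in[0,1]}$ minimizes length in $\mathcal O$ and is the only smooth geodesic with its endpoints. If $\Gamma$ is joined to some $\Gamma_t$ by a smooth geodesic, then*
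$$d(\Gamma,\Gamma_t)^2\le(1-t)\,d(\Gamma,\Gamma_0)^2+t\,d(\Gamma,\Gamma_1)^2-t(1-t)\,d(\Gamma_0,\Gamma_1)^2 .$$

I do not prove that $\iota$ preserves all distances, so I do not claim that the completion of $(\mathcal O,d)$ is itself CAT(0). Nor do I prove Theorem 1 for other pairs $(X,\Gamma_*)$. For those, the next proposition removes the compactness and rationality hypotheses of [SYa] and weakens its pointwise bound to an integral one.

**Proposition 3.** *For any almost Calabi–Yau manifold, any $\mathcal O$ and any $C$, the path metric of $\{\Gamma\in\mathcal O:\int_\Gamma\sec^2\theta\operatorname{Re}\Omega<C\}$ is nondegenerate.*

*Proof.* Given $\Gamma_0\ne\Gamma_1$, choose a compactly supported $n$-form $\beta$ with different integrals over them. Wedging with $\omega$ is an isomorphism from $(n-1)$-forms to $(n+1)$-forms. So, as in Rumin's complex [Ru], $d\beta=\omega\wedge\zeta$ with $\zeta$ compactly supported. Along a path,
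$$\Big|\frac d{dt}\int_{\Gamma_t}\beta\Big|=\Big|\int_{\Gamma_t}h_t\,d\zeta\Big|\le C'\int_{\Gamma_t}|h_t|\sec\theta\operatorname{Re}\Omega\le C'\sqrt C\,\|h_t\|.\qquad\blacksquare$$

**Method and credit.** We encode a Lagrangian by the sublevel homology of a generating function on a fine grid, following the viewpoint of Viterbo and Tamarkin. We construct Bridgeland stability conditions on such diagrams one coordinate at a time. This induction is modeled on Liu's construction for products [Liu], which builds on [AP].

The key step, Proposition 4.2, bounds the algebraic size of an isotopy by $\iint|h||\operatorname{Re}\Omega|$, with no error proportional to volume. Each Lagrangian then defines a filtration in an abelian category, and filtrations form a CAT(0) space [Co]. A conjectural sheaf-theoretic description of stability for symplectic tori appears in [HKKP, §3.5]. Taking limits of non-positively curved quantizations parallels [CS].

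## 2. Preliminaries

### 2.1. Reduction to a cotangent bundle

The universal cover of $X$ is $\mathbb C^n$, and we may assume that $\mathbb R^n$ covers $\Gamma_*$. By Bieberbach's theorem, the stabilizer of $\mathbb R^n$ contains a translation lattice $\Lambda$ of finite index. Put $\mathbb T=\mathbb R^n/\Lambda$. Then $T^*\mathbb T=\mathbb C^n/\Lambda$ covers $X$.

Paths in $\mathcal O$ starting at $\Gamma_*$ lift to exact isotopies of the zero section. The lift of a loop ends at a compact, totally geodesic, exact Lagrangian, which must be the zero section. So lifting injects $\mathcal O$ into the class of the zero section. It preserves geodesics and multiplies all integrals by a fixed degree. After scaling $\Omega$, we may therefore assume
$$X=T^*\mathbb T,\qquad\omega=\sum dx_j\wedge dy_j,\qquad\Omega=e^{i\theta_*}dz,\qquad\Gamma_*=\{y=0\},$$
where $dz=dz_1\wedge\dots\wedge dz_n$ and $|\theta_*|<\pi/2$.

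On $X\times\mathbb R$ put $\alpha=ds+y\cdot dx$. The $(n+1)$-form $\alpha\wedge\Omega$ is closed, hence exact. Integrating a primitive defines a function $\mathcal Z$ of closed oriented immersed Legendrians, which we normalize to vanish on the zero section. Along a family, $\alpha$ pulls back to $h\,dt$, and
$$\frac{d\mathcal Z}{dt}=\int h\,\Omega. \tag{2.1}$$
Each $\Gamma\in\mathcal O$ has a unique Legendrian lift with $\operatorname{Re}\mathcal Z=0$. We always use this lift. Then $\mathcal C=\operatorname{Im}\mathcal Z$, so $\mathcal C$ is single-valued.

For a regular value $x$ of the projection to $\mathbb T$, let $\chi_\Gamma(x,s)$ count the points of the lift over $x$ of height at most $s$. Each point is counted with the sign of the projection.

**Lemma 2.1.** *If $\chi_{\Gamma_0}=\chi_{\Gamma_1}$ almost everywhere, then $\Gamma_0=\Gamma_1$.*

*Proof.* Near a common regular value, the cycle $\Gamma_0-\Gamma_1$ is a signed sum of graphs $y=-ds_j$. By hypothesis, $\sum\pm\delta_{s_j(x)}=0$ for almost every $x$. Since $ds_j=ds_l$ almost everywhere on $\{s_j=s_l\}$, the cycle annihilates every form $\varphi(x,y)\,dx_1\wedge\dots\wedge dx_n$. By Fu's uniqueness theorem [Fu], a locally vertically bounded Lagrangian integral cycle with this property is zero. ∎

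### 2.2. Generating functions

A *generating function* is a $C^2$ function $S=Q(\xi)+B(x,\xi)$ on $\mathbb T\times\mathbb R^k$, where $Q$ is a nondegenerate quadratic form and $B$ and $dB$ are bounded. In a *family* $S_t$, the form $Q$ is fixed and the same conditions hold jointly in $(t,x,\xi)$.

Call $S$ *regular* if $0$ is a regular value of $\partial_\xi S$. Then $\Sigma_S=\{\partial_\xi S=0\}$ is compact, and $(x,-\partial_xS,S)$ immerses it as a Legendrian. This defines $\mathcal Z(S)$ and $\chi_S$. In a regular family, $h=\partial_tS_t$.

We orient $\Sigma_S$ by the Leray form $\lambda$, defined by
$$\lambda\wedge\textstyle\bigwedge_l d(\partial_{\xi_l}S)=(-1)^{\operatorname{ind}Q}dx\wedge d\xi .$$
At each point of $\Sigma_S$, define the real multi-affine polynomial
$$p(\mathbf b)=(-1)^{\operatorname{ind}Q}\det\big(\operatorname{Hess}S-\operatorname{diag}(\mathbf b,0)\big),\qquad\mathbf b\in\mathbb R^n .$$
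For any multi-affine $p$ in $n$ variables, put $\hat p=(-i)^np(-i,\dots,-i)$. On $\Sigma_S$ we have
$$\textstyle\bigwedge_j\big(d(\partial_{x_j}S)-b_j\,dx_j\big)=p(\mathbf b)\,\lambda,\qquad dz=\hat p\,\lambda. \tag{2.2}$$
In particular $p\ne0$.

We use two classical theorems.

- **Existence** [Ch, LS]. A piecewise smooth exact isotopy starting at the zero section is generated by a piecewise smooth regular family $S_t$ with $S_0=Q$.
- **Uniqueness** [V, Th]. Two smooth generating functions of such a Lagrangian agree after adding nondegenerate quadratic forms in new variables, applying a fiberwise diffeomorphism, and adding a constant.

Our normalization of the lift fixes the constant.

Call a $C^2$ function *tame* if it is semialgebraic on every bounded box of the universal cover. Tame partitions of unity exist. So smooth functions and families can be approximated by tame ones, uniformly with two derivatives. The associated sublevel sets are triangulable, so Mayer–Vietoris applies to the closed covers used below.

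Call $S$ *admissible* if it is joined to $Q$ by a tame regular family on which $\operatorname{Re}\Omega>0$. Adding a constant preserves admissibility. Sufficiently close tame approximations of the families given by the existence theorem for paths in $\mathcal O$ consist of admissible functions.

Homology has coefficients in $\mathbb F_2$. We repeatedly use the following deformation principle.

**(D)** *Suppose that $f'\le f$ are continuous and non-increasing along a semiflow, and that $f$ decreases at a rate bounded away from zero on $\{f'\le0<f\}$. Then $\{f\le0\}\subset\{f'\le0\}$ is a homology equivalence.*

Indeed, both sets are invariant, and every compact subset of the larger one flows into the smaller one in finite time.

## 3. Stability conditions on a grid

### 3.1. Conventions

We use stability conditions $(\mathcal P,Z)$ in the sense of [Br], on homotopy categories of stable $\infty$-categories. Phases are measured in radians, so $\mathcal P(t+\pi)=\mathcal P(t)[1]$. If $E$ has Harder–Narasimhan (HN) factors $E_j$, put
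$$\mathbf M(E)=\sum_j|Z(E_j)|,\qquad\rho_w(E)=\sum_j|\operatorname{Im}(wZ(E_j))|\quad(w\in\mathbb C).$$

The function $\rho_w(E)$ is a seminorm in $w$. For $w=e^{-i\gamma}$, it is the sum, over the cohomology objects of $E$ in the heart $\mathcal P(\gamma,\gamma+\pi]$, of the non-negative additive function $\operatorname{Im}(wZ)$. So $\rho_w$ is subadditive in exact triangles. The same holds for $\mathbf M=\frac14\int_0^{2\pi}\rho_{e^{it}}\,dt$.

The distance between slicings $\mathcal P$ and $\mathcal Q$ is the least $\eta$ such that $\mathcal Q(t)\subset\mathcal P[t-\eta,t+\eta]$ for all $t$. It is symmetric [Br, Lemma 6.1].

Call a stability condition *separated* if $|Z|$ is bounded away from zero on nonzero semistable objects. Then $\mathcal P(I)$ has finite length for every interval $I$ of length less than $\pi$. Bridgeland's deformation theorem [Br, Theorem 7.1 and the remark following it] therefore gives:

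**(B)** *Let $(\mathcal P,Z)$ be separated and let $0<\eta<\pi/10$. If a homomorphism $W$ satisfies $|W-Z|<\sin\eta\,|Z|$ on nonzero semistable objects, then there is a stability condition $(\mathcal Q,W)$ with $\operatorname{dist}(\mathcal P,\mathcal Q)<\eta$.*

### 3.2. Adding one coordinate

For each large integer $m$, choose a real matrix $g_m$ with $g_m\Lambda\subset\mathbb Z^n$, such that $g_m/m\to I$. Choose $L$ with $L\mathbb Z^n\subset g_m\Lambda$. Put $K=\lceil m^{3/2}\rceil$ and $R=m^3$.

Let $\mathcal V_n$ be the poset of pairs $(e,\ell)$, where $e$ is a closed cell of the unit cubical grid in $\mathbb R^n$ and $\ell$ is an affine function on $e$ with integer values at the vertices. The order is
$$(e,\ell)\le(e',\ell')\iff e\subset e'\ \text{ and }\ \ell\le\ell'|_e .$$
Let $\mathcal I$ be the quotient category of $\mathcal V_1$ by the free action that translates $e$ by $L\mathbb Z$ and adds $R\mathbb Z$ to $\ell$. Call an edge *steep* if the slope of $\ell$ has absolute value at least $K$.

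For a stable $\infty$-category $\mathcal D$, let $\mathcal D'$ be the category of functors $E:\mathcal I\to\mathcal D$ that send the inclusion of the higher endpoint of each steep edge to an equivalence. Let $v$ range over the finitely many vertices and non-steep edges of $\mathcal I$. Define weights
$$(x_v,y_v)=\Big(\frac1R,\,1\Big)\ \text{ for edges},\qquad(x_v,y_v)=\Big(1+\frac{1-2K}R,\,1-2K\Big)\ \text{ for vertices}.$$
All $x_v$ are positive. In $K_0(\mathcal D)\otimes\mathbb R$, put $\mathsf x(E)=\sum x_v[E_v]$ and $\mathsf y(E)=\sum y_v[E_v]$.

Given $0<|b|<R$, put $a=b/(1-b/R)$. For $c\in\mathbb R$, consider the continuous functions $\phi$ that are integral on $\mathbb Z$ and have slope $\lfloor aj+c\rfloor$ on $[j,j+1]$. There are $R$ of them modulo $R$. Define
$$E(\phi)=\operatorname{cone}\Big(\bigoplus_jE(\{j\},\phi)\to\bigoplus_jE([j,j+1],\phi)\Big),$$
where the map is the difference of the two inclusions. The sums run over the cells of a large interval, omitting its two endpoints if $a<0$. By steepness, enlarging the interval does not change $E(\phi)$. Set
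$$T_bE=(1-b/R)\int_0^{|a|L}\sum_{\phi\bmod R}E(\phi)\,dc .$$
This is a finite formal combination of exact functors with positive coefficients. We extend numerical functions to such combinations linearly.

**Lemma 3.1.** $[T_bE]=\mathsf y(E)-b\,\mathsf x(E)$.

*Proof.* From the class of each edge, subtract the class of its right endpoint if its slope is non-negative, and that of its left endpoint otherwise. These differences vanish for steep edges, and their sum over $\mathcal I$ is $\mathsf y(E)$.

The class $[E(\phi)]$ is the sum of the differences along $\phi$, minus $\operatorname{sign}(a)$ times the class of the vertex where the slope changes sign. Under $\int dc\sum_\phi$, every edge of $\mathcal I$ receives weight $1$, and every vertex occurs as the exceptional vertex with weight $|a|$. The total is $\mathsf y-a(\mathsf x-\mathsf y/R)$. Multiplying by $1-b/R$ gives the result. ∎

**Proposition 3.2.** *Let $(\mathcal P,Z)$ be a separated stability condition on $\mathcal D$. Then $\mathcal D'$ has a separated stability condition $(\mathcal P',Z')$ with $Z'=Z\mathsf x-iZ\mathsf y$ such that, for all $E$, $w$ and $b$,*
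$$\mathbf M'(E)\ge\sum_vx_v\mathbf M(E_v), \tag{3.1}$$
$$\rho'_w(E)\le\sum_vx_v\,\rho_{(1-ib)w}(E_v)+\rho_{-iw}(T_bE), \tag{3.2}$$
$$\sum_vx_v\,\rho_w(E_v)\le\frac{\rho_w(T_bE)+\rho_w(T_{-b}E)}{2|b|}. \tag{3.3}$$

*Proof.* **Construction.** Let $\mathcal S(t)$ consist of the functors with values in $\mathcal P(t)$. Truncations are functorial, and each functor has only finitely many values up to equivalence. So $(\mathcal S,Z\mathsf x)$ is a separated stability condition, with mass $\mathbf M_{\mathcal S}(E)=\sum x_v\mathbf M(E_v)$.

Choose $\vartheta<\pi/2$ with $|y_v|\le x_v\tan\vartheta$ for all $v$. Put $Z_u=Z\mathsf x-iuZ\mathsf y$ for $0\le u\le1$. For $0\ne E\in\mathcal S(t)$,
$$\operatorname{Re}(e^{-it}Z_u(E))=\mathbf M_{\mathcal S}(E),\qquad|\arg(e^{-it}Z_u(E))|\le\vartheta. \tag{3.4}$$

Suppose that $(\mathcal Q,Z_u)$ is a stability condition with $\operatorname{dist}(\mathcal Q,\mathcal S)<\pi/2$. We claim that
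$$\operatorname{dist}(\mathcal Q,\mathcal S)\le\vartheta,\qquad|Z_u(E)|\ge\mathbf M_{\mathcal S}(E)\ \text{ for $\mathcal Q$-semistable }E. \tag{3.5}$$

Rotate so that $E\in\mathcal Q(0)$. Let its $\mathcal S$-factors $E_1,\dots,E_l$ have phases $t_1>\dots>t_l$, all in $(-\frac\pi2,\frac\pi2)$. Let $F_j\to E\to G_j$ split off the first $j$ factors. Both $F_j$ and $G_j$ lie in $\mathcal Q(-\pi,\pi)$. Since $F_j$ is an extension of $E$ by $G_j[-1]$, it lies in $\mathcal Q(-\pi,0]$. Hence $\operatorname{Im}Z_u(F_j)\le0$, with equality for $j=l$.

In particular, $\operatorname{Im}Z_u(E_1)\le0\le\operatorname{Im}Z_u(E_l)$. By (3.4), $t_1\le\vartheta$ and $t_l\ge-\vartheta$. Moreover, (3.4) and summation by parts give
$$|Z_u(E)|=\sum_j\frac{\mathbf M_{\mathcal S}(E_j)}{\cos t_j}-\sum_{j<l}(\tan t_j-\tan t_{j+1})\operatorname{Im}Z_u(F_j)\ge\mathbf M_{\mathcal S}(E).$$
This proves (3.5).

It follows that $(\mathcal Q,Z_u)$ is separated, and that $|Z_{u'}-Z_u|\le|u'-u|\tan\vartheta\,|Z_u|$ on its semistable objects. Apply (B) with a fixed $\eta<\min(\frac\pi{10},\frac\pi2-\vartheta)$. It increases $u$ by a fixed amount and preserves the hypothesis of the claim. After finitely many steps we reach $u=1$. Then (3.1) follows from (3.5) and subadditivity of $\mathbf M_{\mathcal S}$.

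**The inequalities.** Let $\mathcal B$ be the heart of a bounded t-structure on $\mathcal D'$. Let $F:\mathcal D'\to\mathcal D$ be exact and let $u\in e^{-i\psi}\mathbb R_{>0}$. Call $(F,u)$ *adapted* if $F\mathcal B\subset\mathcal P(\psi-\pi,\psi+\pi]$.

In that case, objects of $F\mathcal B$ have cohomology only in degrees $0$ and $1$ for the heart $\mathcal P(\psi,\psi+\pi]$. So there are exact sequences
$$0\to H^1(FH_{\mathcal B}^{j-1}E)\to H^j(FE)\to H^0(FH_{\mathcal B}^jE)\to0,$$
and therefore
$$\rho_u(FE)=\sum_j\rho_u(FH^j_{\mathcal B}E). \tag{3.6}$$
Also, if $0\to E_+\to E\to E_-\to0$ is exact in $\mathcal B$, then $H^0FE_+$ injects into $H^0FE$, and $H^1FE$ surjects onto $H^1FE_-$. Thus
$$\operatorname{Im}(uZ(FE_+))-\operatorname{Im}(uZ(FE_-))\le\rho_u(FE). \tag{3.7}$$

To prove (3.2), let $w=e^{-i\gamma}$ and take $\mathcal B=\mathcal S(\gamma-\frac\pi2,\gamma+\frac\pi2]$. The pairs $(E\mapsto E_v,\,(1-ib)w)$ and $(E\mapsto E(\phi),\,-iw)$ are adapted. By (3.6) and subadditivity of $\rho_w'$, we may assume $E\in\mathcal B$. Then $E\in\mathcal P'(\gamma-\pi,\gamma+\pi)$.

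Let $E_+\to E\to E_-$ be the $\mathcal P'$-truncation at $\gamma$. By (3.5), the $\mathcal S$-phases of $E_+$ exceed $\gamma-\frac\pi2$, and those of $E_-$ are less than $\gamma+\frac\pi2$. The triangle then shows that $E_\pm\in\mathcal B$. We have
$$\rho'_w(E)=\operatorname{Im}(wZ'(E_+))-\operatorname{Im}(wZ'(E_-)).$$
By Lemma 3.1, $Z'=(1-ib)Z\mathsf x-iZT_b$. Summing (3.7) over the adapted pairs proves (3.2).

To prove (3.3), take $\mathcal B=\mathcal S(\gamma-\pi,\gamma]$. All the functors involved are adapted with $u=w$, so again we may assume $E\in\mathcal B$. The left side is then $|\operatorname{Im}(wZ\mathsf x(E))|$, and $2b\,\mathsf x(E)=[T_{-b}E]-[T_bE]$. ∎

### 3.3. Iteration

Start with $\mathcal D_0=D^b(\mathbb F_2)$, with $Z$ the Euler characteristic and vector spaces in phase $0$. Define $\mathcal D_n=\mathcal D_{n-1}'$, and give it the stability condition of Proposition 3.2.

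Put $T_{\mathbf b}=T_{b_1}\cdots T_{b_n}$. By Lemma 3.1, the Euler characteristic $p_E(\mathbf b)=\chi(T_{\mathbf b}E)$ is multi-affine in $\mathbf b$, and
$$Z(E)=\hat p_E. \tag{3.8}$$

**Lemma 3.3.** *Let $p\ne0$ be a real multi-affine polynomial in $n$ variables, let $w\in\mathbb C$, and let $\eta>0$. There are finitely many $c_r\ge0$ and $\mathbf b_r\in(\mathbb R\setminus0)^n$ with*
$$p(\mathbf b_r)\ne0,\qquad\sum_rc_r|p(\mathbf b_r)|<|\operatorname{Im}(w\hat p)|+\eta, \tag{3.9}$$
*such that, for all large $m$ and all $E\in\mathcal D_n$,*
$$\rho_w(E)\le\sum_rc_r\dim H_*(T_{\mathbf b_r}E).$$

*Proof.* For $n=0$, we have $\rho_w=|\operatorname{Im}w|\dim H_*$.

For $n>0$, write $p=p_0-b_np_1$, and put $p^b=p_0-bp_1$ and $u=(1-ib)w$. By (3.2) and (3.3), for $b'>0$,
$$\rho_w(E)\le\rho_{-iw}(T_bE)+\frac{\rho_u(T_{b'}E)+\rho_u(T_{-b'}E)}{2b'}.$$
Choose $b\neq0$ with $p^b\ne0$, and choose $b'$ large. Apply the inductive hypothesis to $(p^b,-iw)$ and $(p^{\pm b'},u)$. Up to an arbitrarily small error, the resulting sum in (3.9) is at most
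$$|\operatorname{Im}(-iw\,\widehat{p^b})|+|\operatorname{Im}(u\hat p_1)|.$$
The two numbers inside the absolute values add up to $\operatorname{Im}(w\hat p)$. So it suffices to make one of them small.

If $\hat p_1=0$, the second vanishes. If $\operatorname{Re}(w\hat p_1)\ne0$, the first is a nonconstant affine function of $b$, and we take $b$ near its root. In the remaining case, choose a small $w'$ with $\operatorname{Re}(w'\hat p_1)\ne0$, and use $\rho_w\le\rho_{w-w'}+\rho_{w'}$. ∎

## 4. The main estimate

For a function $S$, put $S^m(x,\xi)=m^2S(g_m^{-1}x,\xi/m)$. For tame generating functions $S\ge S'$ with the same $Q$, define a functor on $\mathcal V_n$ by
$$E(S,S')(e,\ell)=C_*\big(\{S'^m\le\ell\},\{S^m\le\ell\}\big)[-\operatorname{ind}Q],$$
where the sets are taken in $e\times\mathbb R^k$. We regard any $L\mathbb Z^n$-periodic functor $E$ on $\mathcal V_n$ as a functor on $\mathcal I^n$ by
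$$\big((e_j,\ell_j)\big)_j\longmapsto\bigoplus_{s\in R\mathbb Z}E\Big(\prod_je_j,\ \sum_j\ell_j+s\Big).$$

For large $m$, this gives an object $E(S,S')\in\mathcal D_n$. Indeed, $|\partial_xS^m|=O(m)<K$, and similarly for $S'$. So sliding toward the higher end of a steep edge preserves both sublevel sets.

For finiteness, cut off $S-S'$ at large $|\xi|$. By (D), applied to the descending flow of $Q$ there, this does not change the object. Excision then reduces to compact semialgebraic pairs.

For $S\ge S'\ge S''$, there is an exact triangle
$$E(S,S')\to E(S,S'')\to E(S',S'').$$

**Lemma 4.1.** *Let $f_0\ge f_1$ be semialgebraic $C^2$ functions on $\mathbb R^{n+k}$ that agree outside a compact set, and let $f_t=(1-t)f_0+tf_1$. Let $\mathbf b\in(\mathbb R\setminus0)^n$. Suppose that, for an invertible symmetric matrix $\mathcal H$,*
$$\|\operatorname{Hess}f_j-\operatorname{diag}(\mathbf b,0)-\mathcal H\|\le\tfrac12\|\mathcal H^{-1}\|^{-1}\quad\text{everywhere},\qquad j=0,1.$$
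*For $c\in\mathbb R^n$, let $\phi$ run over the integer shifts of $\sum_l\phi_l(x_l)$, where $\phi_l$ is associated with $(b_l,c_l)$ as in §3.2. Then*
$$m^{-n-2}\int_{\mathbb R^n}\sum_\phi\dim H_q\big(\{f_1^m\le\phi\},\{f_0^m\le\phi\}\big)\,dc$$
*tends to $\int_0^1\int_{\Sigma_{f_t}}(f_0-f_1)\,|p(\mathbf b)\lambda|\,dt$ if $q=\operatorname{ind}\mathcal H$, and to $0$ otherwise.*

*Proof.* All constants below are independent of $m$, $c$ and $\phi$. Only $|c|=O(m)$ contributes: for larger $c$, apply (D) to motion in the direction of $c$ near the support of $f_0^m-f_1^m$.

Subtract $\sum_l(\frac12a_lx_l^2+c_lx_l)$ from $f_t^m$ and from $\phi$, and call the results $u_t$ and $g$. Then $g$ is $C$-Lipschitz. For large $m$, the map $\nabla u_t$ is a uniformly bi-Lipschitz diffeomorphism. So $u_t$ has exactly one critical point $z_t$, of index $\operatorname{ind}\mathcal H$, and $|z_0-z_1|=O(m)$.

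Fix $j\in\{0,1\}$. Choose a cube of fixed size centered at $z_j$ such that $|\nabla u_j|\ge2C$ outside the cube of half that size. Use the descending unit gradient flow of $u_j$, cut off between the two cubes. By (D), an inclusion $\{u_j\le g'\}\subset\{u_j\le g''\}$, with $g'\le g''$ both $C$-Lipschitz, is a homology equivalence whenever the two sets agree in the cube.

Comparing through their maximum, we may therefore replace $g$ by its composition with the nearest-point projection to the cube. The resulting sets belong to a single semialgebraic family, so their Betti numbers are bounded by Hardt's triviality theorem [BCR].

Put $s_j=g(z_j)-u_j(z_j)$. If $|s_j|$ exceeds a constant $C'$, we may in the same way replace $g$ by the constant $g(z_j)$. By Morse theory, the group $H_*(\mathbb R^{n+k},\{u_j\le g\})$ thus has the following properties.

- Its dimension is always bounded.
- It vanishes if $s_j>C'$.
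- If $s_j<-C'$, it is $\mathbb F_2$ in degree $\operatorname{ind}\mathcal H$, and it is unchanged when $g$ is lowered by a constant.

So the homology of the pair in the lemma has bounded dimension. It vanishes if $s_0,s_1>C'$. It also vanishes if $s_0,s_1<-C'$, since we can then lower $g$ until the two sets coincide. It is $\mathbb F_2$ in degree $\operatorname{ind}\mathcal H$ if $s_0<-C'$ and $s_1>C'$.

Shifting $\phi$ shifts $s_0$ and $s_1$ by the same integer, and
$$s_1-s_0=u_0(z_0)-u_1(z_1)+O(m)=\int_0^1(f_0^m-f_1^m)(z_t)\,dt+O(m).$$
Hence the sum over $\phi$ equals this integral up to $O(m)$ in degree $\operatorname{ind}\mathcal H$, and is $O(m)$ in the other degrees.

Now integrate over $c$, changing variables from $c$ to $z_t$ by (2.2). The errors total $O(m^{n+1})$. Rescaling gives the result, since $a_l\to b_l$ and $g_m/m\to I$. ∎

Put $\nu=R^{n-1}[g_m\Lambda:L\mathbb Z^n]\,m^{n+2}$. Choose $w_m\in\mathbb Q(i)$ with $|w_m|=1$ and $w_m\to e^{i\theta_*}$. **From now on we replace $Z$ by $w_mZ/\nu$ and rotate the slicing accordingly.** Limits are taken as $m\to\infty$.

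**Proposition 4.2.** *Let $(S_t)_{t\in[0,1]}$ be a tame regular family with $\partial_tS_t\le0$, and let $E=E(S_0,S_1)$. Then, for every $w$,*
$$Z(E)\to\int_0^1\!\!\int_{\Sigma_{S_t}}|h|\,\Omega\,dt,\qquad\limsup\rho_w(E)\le\int_0^1\!\!\int_{\Sigma_{S_t}}|h|\,|\operatorname{Im}(w\Omega)|\,dt .$$

*Proof.* Since $\rho_w$ is a seminorm in $w$, it suffices to treat $w_m=1$ and $\Omega=dz$. Fix $\eta>0$.

At each point of the compact set $\{(t,z):z\in\Sigma_{S_t}\}$, apply Lemma 3.3 to the polynomial $p$. Add to the resulting list, with coefficient zero, the $2^n$ vertices of a generic box. The values at these vertices determine any multi-affine polynomial. On a neighborhood of the given Hessian matrix, (3.9) persists and the Hessian hypothesis of Lemma 4.1 holds for every $\mathbf b_r$. Finitely many such neighborhoods cover all the Hessians that occur.

Choose a finite tame partition of unity $\zeta_0,\dots,\zeta_J$. Let $\zeta_0$ be supported at large $|\xi|$, and let the other $\zeta_j$ be supported in very small balls. Next subdivide $[0,1]$ into intervals of very small length $\tau$. Pass from $S_t$ to $S_{t+\tau}$ by subtracting the functions $\zeta_j(S_t-S_{t+\tau})$ one at a time. This expresses $E$ as an iterated extension of objects $E'$, whose number is independent of $m$.

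If $j=0$, or if $\Sigma_{S_t}$ misses the doubled open ball, then $E'=0$ by (D).

Otherwise, cut off the second-order Taylor remainder. This extends the two functions defining $E'$ from a neighborhood of the ball to semialgebraic functions $f_0\ge f_1$ on $\mathbb R^{n+k}$. Their Hessians lie everywhere in one of the chosen neighborhoods.

By excision, the functor $E'$ on $\mathcal V_n$ is the direct sum of the $g_m\Lambda$-translates of the functor associated with $(f_0,f_1)$. By Mayer–Vietoris, the iterated cones defining $T_{\mathbf b}$ compute the homology of the pairs in Lemma 4.1. The sums and integrals in $T_{\mathbf b}$ unfold as follows.

- The translates by $L\mathbb Z^n$ unfold $\prod_l[0,|a_l|L)$ to $\mathbb R^n$.
- The remaining translates contribute the factor $[g_m\Lambda:L\mathbb Z^n]$.
- The constants modulo $R$ contribute the factor $R^{n-1}$.

Consequently,
$$\nu^{-1}\dim H_*(T_{\mathbf b_r}E')\to\int_0^1\!\!\int_{\Sigma_{f_t}}(f_0-f_1)\,|p(\mathbf b_r)|\,\lambda\,dt .$$
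The same limit holds for the Euler characteristic, with $p(\mathbf b_r)$ in place of its absolute value. Now (3.8), Lemma 3.3 and (2.2) give
$$Z(E')\to\iint(f_0-f_1)\,\Omega\,dt,\qquad\limsup\rho_w(E')\le\iint(f_0-f_1)\big(|\operatorname{Im}(w\Omega)|+\eta\lambda\big)\,dt .$$

Sum over all steps, using additivity of $Z$ and subadditivity of $\rho_w$. As $\tau\to0$, the intermediate functions approach $S_t$ locally in $C^2$, and $(S_t-S_{t+\tau})/\tau\to|h|$. So the sums converge to the corresponding integrals over the family. Finally let $\eta\to0$. ∎

## 5. Proof of parts (a) and (c)

### 5.1. Asymptotic phases

Let $\mathcal A=\mathcal P(-\frac\pi2,\frac\pi2]$. This is an abelian category, and $r=\operatorname{Re}Z$ is non-negative and additive on it. Write $H^{\rm ev}E$ and $H^{\rm odd}E$ for the direct sums of the even and odd cohomology objects of $E$ in $\mathcal A$. Then $\rho_i(E)=r(H^{\rm ev}E)+r(H^{\rm odd}E)$.

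Objects below are sequences indexed by $m$. Call an object *negligible* if its mass tends to zero. For $A\in\mathcal A$ and $|\gamma|<\pi/2$, define
$$A\preceq\gamma\iff\sup_{J\subset A}\operatorname{Im}(e^{-i\gamma}Z(J))\to0,\qquad A\succeq\gamma\iff\inf_{A\twoheadrightarrow J}\operatorname{Im}(e^{-i\gamma}Z(J))\to0 .$$
The supremum is the sum of the positive values of $\operatorname{Im}(e^{-i\gamma}Z)$ on the HN factors of $A$. The infimum is the sum of the negative values. The first condition passes to subobjects and the second to quotients. Negligible objects satisfy both.

If $\gamma_0\preceq A\preceq\gamma_1$ and $|\gamma_0|,|\gamma_1|\le\gamma<\pi/2$, then
$$\cos\gamma\;\mathbf M(A)\le r(A)+o(1). \tag{5.1}$$
This follows by summing over HN factors the elementary inequality
$$\cos\gamma-\cos t\le C\big(\sin(t-\gamma_1)_++\sin(\gamma_0-t)_+\big),\qquad|t|\le\tfrac\pi2 .$$
In particular, such an $A$ is negligible if $r(A)\to0$.

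**Lemma 5.1.** *Let $E$ be a fixed finite iterated extension of objects as in Proposition 4.2, whose families have phases in $[\gamma_0,\gamma_1]\subset(-\frac\pi2,\frac\pi2)$. Then $H^{\rm odd}E$ is negligible, and $\gamma_0\preceq H^{\rm ev}E\preceq\gamma_1$.*

*Proof.* Suppose that $\operatorname{Im}(we^{it})\le0$ on $[\gamma_0,\gamma_1]$. By Proposition 4.2, the HN factors $E_j$ satisfy
$$\sum_j\big(\operatorname{Im}(wZ(E_j))\big)_+=\tfrac12\big(\rho_w(E)+\operatorname{Im}(wZ(E))\big)\to0 .$$
Apply this with $w=e^{-i\gamma_1}$, $w=-e^{-i\gamma_0}$ and $w=-i$. The first two choices give the phase bounds. The sum of the three functions $(\operatorname{Im}(we^{it}))_+$ is positive on $[\frac\pi2,\frac{3\pi}2]$, which gives the claim about $H^{\rm odd}E$. ∎

### 5.2. Lagrangians as subobjects

Fix a large integer $\kappa$ such that the fiberwise critical values of the functions under discussion lie in $(1-\kappa,\kappa-1)$. Let $\mathcal W\subset\mathcal V_n$ be the order-convex subset on which $-m^2\kappa\le\max_e\ell<m^2\kappa$. Put $O=\{S^m\le-m^2\kappa\}\subset e\times\mathbb R^k$. On $\mathcal W$ define
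$$N_S=C_*(\{S^m\le\ell\}\cup O,\,O)[-\operatorname{ind}Q],\qquad U=C_*(e\times\mathbb R^k,\,O)[-\operatorname{ind}Q],$$
and extend both functors by zero. There is a natural map $N_S\to U$. These functors have three properties.

1. On $\mathcal W$, the homology of $U$ is the constant functor $\mathbb F_2$ in degree zero. So $U$ is canonically independent of $S$. The map $N_S\to U$ is unchanged by fiberwise diffeomorphisms. By the Thom isomorphism, which is natural in $(e,\ell)$, it is also unchanged by adding quadratic forms in new variables.

2. For $S\ge S'$, inclusion gives a map $N_S\to N_{S'}$ over $U$. For tame functions and large $m$, its cone is $E(S,S')$.

   On $\mathcal W$ this follows from excision and fiberwise Morse theory. Off $\mathcal W$, the complex $E(S,S')$ is acyclic. To see this, use steepness to pass to a face on which $\ell$ varies by at most $nK<m^2$. On that face, $\ell$ lies above all fiberwise critical values or below all of them.

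3. Regard constants as generating functions with $k=0$. Then
$$U=E(\kappa,-\kappa),\qquad N_{Q+c}=E(\kappa,c),\qquad\operatorname{cone}(N_{Q+c}\to U)=E(c,-\kappa).$$

In particular, $N_S\in\mathcal D_n$ for tame $S$, and $r(H^{\rm ev}U)\to2\kappa V$. Define
$$A_S=\operatorname{im}(H^{\rm ev}N_S\to H^{\rm ev}U).$$
If $S\ge S'$, then $A_S\subset A_{S'}$.

**Lemma 5.2.** *Let $S$ be admissible, with phase in $[\gamma_0,\gamma_1]$ on $\Sigma_S$.*

*(i) The objects $H^{\rm odd}N_S$ and $\ker(H^{\rm ev}N_S\to A_S)$ are negligible, and*
$$Z(A_S)\to\kappa\textstyle\int_{\Gamma_*}\Omega-\mathcal Z(S).$$

*(ii) For each constant $C>0$, we have $\gamma_0\preceq A_{S-C}/A_S\preceq\gamma_1$.*

*Proof.* (i) Take a positive family joining $Q$ to $S$, and add a large affine function of $t$. This gives decreasing positive families from $Q+c$ to $S$ and from $S$ to $Q-c$. By properties 2 and 3, Lemma 5.1 applies to $N_S$ and to $N'=\operatorname{cone}(N_S\to U)$.

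The kernel in (i) is a subobject of $H^{\rm ev}N_S$ and a quotient of the negligible object $H^{\rm odd}N'$. By (5.1) it is negligible. The limit follows from Proposition 4.2 and (2.1).

(ii) By Lemma 5.1, the object $B=H^{\rm ev}E(S,S-C)$ has the stated bounds. Let $J\subset B$ be the cokernel of $H^{\rm ev}N_S\to H^{\rm ev}N_{S-C}$. The quotient $B/J$ embeds in $H^{\rm odd}N_S$, so it is negligible by (5.1).

The kernel of the surjection $J\to A_{S-C}/A_S$ is a quotient of the kernel in (i) for $S-C$. It too is negligible by (5.1). Hence subobjects and quotients of $A_{S-C}/A_S$ have, up to a uniform $o(1)$, the charges of subobjects and quotients of $B$, respectively. ∎

For subobjects of $H^{\rm ev}U$, put $\delta(A,A')=r(A+A')-r(A')$. This satisfies the triangle inequality and vanishes if $A\subset A'$.

**Lemma 5.3.** *For a tame regular family $S_t$ with $\operatorname{Re}\Omega>0$,*
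$$\limsup\delta(A_{S_0},A_{S_1})\le\int_0^1\!\!\int_{\Sigma_{S_t}}h_+\operatorname{Re}\Omega\,dt .$$

*Proof.* Choose a tame function $k_t\ge0$, equal to a large constant at large $|\xi|$, such that $k_t>\partial_tS_t$ everywhere and $k_t\le h_++\eta$ on $\Sigma_{S_t}$. For small $\tau$, the function $S_t+\tau k_t$ dominates both $S_t$ and $S_{t+\tau}$. Hence
$$\delta(A_{S_t},A_{S_{t+\tau}})\le r(A_{S_t}/A_{S_t+\tau k_t})\le\rho_i\big(E(S_t+\tau k_t,S_t)\big).$$
Apply Proposition 4.2 and sum over a subdivision of $[0,1]$. Then let $\tau\to0$ and $\eta\to0$. ∎

### 5.3. Conclusion

Take any path from $\Gamma_0$ to $\Gamma_1$. Approximate its generating family by a tame family $S_t$ of admissible functions, normalized so that $\operatorname{Re}\mathcal Z(S_0)=\operatorname{Re}\mathcal Z(S_1)=0$. Put
$$I_{01}=(A_{S_0}+A_{S_1})/A_{S_1},\qquad I_{10}=(A_{S_0}+A_{S_1})/A_{S_0}.$$
Then $[A_{S_0}]-[A_{S_1}]=[I_{01}]-[I_{10}]$.

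For $C\ge\sup|S_0-S_1|$, the object $I_{01}$ is a subobject of $A_{S_1-C}/A_{S_1}$ and a quotient of $A_{S_0}/A_{S_0+C}$. The symmetric statement holds for $I_{10}$. By Lemma 5.2(ii), inequality (5.1) applies to both objects, with $\gamma$ the maximum of $|\theta|$ **at the two endpoints only**.

Define a seminorm on $K_0(\mathcal D_n)$ by
$$\|E\|_K=\nu^{-1}\sum x_{v_1}\cdots x_{v_n}\,|\chi(E_{v_1,\dots,v_n})|,$$
where the sum runs over $n$-tuples of vertices. By (3.1), $\|E\|_K\le\mathbf M(E)$.

The vertex weights tend to $1$, and $R>2\kappa m^2$ for large $m$. By fiberwise Morse theory, the Euler characteristic of $N_S$ at a vertex is the value of $\chi_S$ at the rescaled point. This holds off a closed null set, and $\chi_S$ is locally constant there. Passing to the limit in the Riemann sums gives
$$\liminf\|[N_{S_0}]-[N_{S_1}]\|_K\ge\|\chi_{S_0}-\chi_{S_1}\|_{L^1(\mathbb T\times\mathbb R)}.$$
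Together with Lemma 5.2(i) and (5.1), this yields
$$\cos\gamma\,\|\chi_{S_0}-\chi_{S_1}\|_{L^1}\le\liminf\big(\delta(A_{S_0},A_{S_1})+\delta(A_{S_1},A_{S_0})\big). \tag{5.2}$$

By Lemma 5.3, the right side is at most $\iint|h|\operatorname{Re}\Omega\,dt$. As the tame approximations converge in $C^2$, this integral and $\gamma$ converge, and $\chi_{S_j}\to\chi_{\Gamma_j}$ almost everywhere. By Fatou's lemma,
$$d_1(\Gamma_0,\Gamma_1)\ \ge\ \Big(\min_{\Gamma_0\cup\Gamma_1}\cos\theta\Big)\,\|\chi_{\Gamma_0}-\chi_{\Gamma_1}\|_{L^1}. \tag{5.3}$$
With Lemma 2.1, this proves (a).

For (c), let $[\gamma_0,\gamma_1]$ be the phase range of $S_1$. Then $I_{01}\preceq\gamma_1$ and $I_{10}\succeq\gamma_0$, so
$$\operatorname{Im}\big(Z(I_{01})-Z(I_{10})\big)\le\tan\gamma_1\;r(I_{01})-\tan\gamma_0\;r(I_{10})+o(1).$$
By Lemma 5.2(i), $Z(I_{01})-Z(I_{10})\to\mathcal Z(S_1)-\mathcal Z(S_0)$, whose real part is zero. So the two ranks agree up to $o(1)$, and each is at most $\frac12\iint|h|\operatorname{Re}\Omega\,dt+o(1)$. Pass to the smooth path and take the infimum over paths. This proves the inequality in (c). Since $\Gamma_*$ has constant phase, it minimizes $\mathcal C$. ∎

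## 6. Proof of part (b)

### 6.1. The space $\mathcal Y$

For fixed $m$, the rank $r$ takes values in a discrete group, because the weights and $w_m$ are rational. Pass to the Serre quotient of $\mathcal A$ by the objects of rank zero. There the subobjects of $H^{\rm ev}U$ form a modular lattice of finite length, with strictly increasing rank function $r$.

By Cornut's theorem [Co, §2.3], the $\mathbb R$-filtrations of such a lattice form a complete CAT(0) space for the distance
$$D(F,G)^2=\sum_{s,t}(s-t)^2\,r(\operatorname{gr}^F_s\operatorname{gr}^G_t).$$
We use increasing filtrations. The number $\delta(F_s,G_t)$ is the total rank of the graded pieces with first index at most $s$ and second index greater than $t$. Hence
$$D(F,G)^2=2\iint_{s<t}\big(\delta(F_s,G_t)+\delta(G_s,F_t)\big)\,ds\,dt, \tag{6.1}$$
and, by Cauchy–Schwarz,
$$\int\big(\delta(F_s,G_s)+\delta(G_s,F_s)\big)\,ds\le D(F,G)\,r(H^{\rm ev}U)^{1/2}. \tag{6.2}$$

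For tame $S$, define $F^S_s=A_{S-s}$ for $-\kappa/2\le s<\kappa/2$. Set $F^S_s=0$ below this range and $F^S_s=H^{\rm ev}U$ above it. The values at the finitely many jumps do not matter.

Give the space of filtrations the metric $D/\sqrt\kappa$ and the base point $F^0$. Take an ultralimit as $m\to\infty$, and then an ultralimit as $\kappa\to\infty$. The result $\mathcal Y$ is a complete CAT(0) space [BH, II.3.10].

Suppose that $F_s\subset G_{s+\eta}$ and $G_s\subset F_{s+\eta}$ for all $s$. Then $D(F,G)^2\le\eta^2r(H^{\rm ev}U)$, so the limiting distance is at most $\eta\sqrt{2V}$. Since $S-Q$ is bounded, each tame $S$ defines a point $\iota(S)\in\mathcal Y$.

Let $S$ and $S'$ be tame and uniformly within $\eta$ of two normalized generating functions of the same $\Gamma$. By the uniqueness theorem and properties 1 and 2 of §5.2, there are maps $N_{S+\eta-s}\to N_{S'-\eta-s}$ over $U$, and likewise with $S$ and $S'$ exchanged. Therefore
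$$d_{\mathcal Y}(\iota S,\iota S')\le2\eta\sqrt{2V}.$$
We may thus define $\iota(\Gamma)$ as the limit of $\iota(S)$ over tame approximations. It is independent of the generating function and of the approximations.

### 6.2. Injectivity and the upper bound

Apply (5.2) to $S_0-s$ and $S_1-s$ for $|s|<\kappa/2$. By (6.2) and Fatou's lemma,
$$\sqrt{2V}\,d_{\mathcal Y}(\iota\Gamma_0,\iota\Gamma_1)\ge\cos\gamma\,\|\chi_{\Gamma_0}-\chi_{\Gamma_1}\|_{L^1}.$$
So $\iota$ is injective.

Next apply Lemma 5.3 to the family $S_t-s-ut$. This gives
$$\limsup\delta(A_{S_0-s},A_{S_1-s-u})\le\iint(h-u)_+\operatorname{Re}\Omega\,dt .$$
The reversed path gives the same bound with $-h$ in place of $h$. The integrand of (6.1) vanishes unless $-\kappa/2\le s<t<\kappa/2$. Since $2\int_0^\infty(h-u)_+\,du=h_+^2$, we obtain
$$d_{\mathcal Y}(\iota\Gamma_0,\iota\Gamma_1)^2\le\int_0^1\|h_t\|^2\,dt. \tag{6.3}$$
Thus $\iota$ does not increase lengths.

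### 6.3. The lower bound

Given a smooth path, choose its horizontal parametrization $f:\Gamma_0\times[0,1]\to X$, characterized by $i_{\partial_t}f^*\operatorname{Re}\Omega=0$. Since $\Omega$ is closed, $f^*\operatorname{Re}\Omega$ is the pullback of $\mu=\operatorname{Re}\Omega|_{\Gamma_0}$. In this parametrization, Solomon's covariant derivative is $\partial_t$ [S2, §4]. So geodesics are the paths with $\partial_th=0$. Put $\bar h(q)=\int_0^1h(q,t)\,dt$.

**Lemma 6.1.** *If $\eta>\sup|\partial_th|$, then*
$$d_{\mathcal Y}(\iota\Gamma_0,\iota\Gamma_1)^2\ge\int_{\Gamma_0}\bar h^2\mu-8\eta V\sup|\bar h|.$$

*Proof.* Let $S_t$ generate the path. Fix $s$, and fix $0\le u\le\sup|\bar h|$. Put
$$\tilde S_t=S_t-s-ut+\eta,\qquad k=h-u .$$
Let $\sigma:\mathbb R\to[0,1]$ have derivative $\frac{15}{16}(1-\tau^2)_+^2$. With $\tau$ as an extra fiber variable, define
$$W_\pm(x,\xi,\tau)=\tilde S_{\sigma(\tau)}(x,\xi)\pm\eta\tau^2 .$$

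The fiber-critical points of $W_\pm$ correspond to the pairs $(q,\tau)\in\Gamma_0\times\mathbb R$ with
$$\sigma'(\tau)\,k(q,\sigma(\tau))\pm2\eta\tau=0 .$$
All solutions have $|\tau|<1$. At a solution, the $\tau$-derivative of the left side is
$$\pm2\eta\,(1-\tau\sigma''/\sigma')+\sigma'^2\,\partial_tk .$$
This has sign $\pm$, because $\tau\sigma''\le0$ and $\sigma'<1$. So there is exactly one solution $\tau_\pm(q)$, and $W_\pm$ is regular. Its Lagrangian is $q\mapsto f(q,\sigma(\tau_\pm(q)))$, on which $\operatorname{Re}\Omega$ pulls back to $\mu$.

The same argument applies with $v\sigma$ in place of $\sigma$, for $0\le v\le1$. Thus $W_\pm$ is joined to $\tilde S_0\pm\eta\tau^2$ through positive regular functions.

By Stokes' theorem applied to $\alpha\wedge\operatorname{Re}\Omega$,
$$\operatorname{Re}\big(\mathcal Z(\tilde S_1)-\mathcal Z(W_+)\big)=\int_{\Gamma_0}\Big(\int_{\sigma(\tau_+)}^1k\,dt-\eta\tau_+^2\Big)\mu\ \ge\ \int_{\Gamma_0}(\bar h-u)_+\,\mu-\eta V. \tag{6.4}$$
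For the inequality, note that $\tau_+(q)$ maximizes the expression in parentheses, and compare with $\tau=\pm1$.

Now replace $S_t$ by a close tame approximation. Then $W_\pm$ are admissible, and (6.4) holds up to an arbitrarily small error. This error is uniform in $s$ and $u$, and we omit it.

Let $G$ be defined like $N_{W_-}$, but restricted to $|\tau|\le1$ and shifted by $\operatorname{ind}Q$. The regions $|\tau|\ge1$ contribute acyclic complexes, by (D) applied to the outward flow. The quadratic part of $W_-$ has index $\operatorname{ind}Q+1$. So Mayer–Vietoris gives an exact triangle
$$N_{S_0-s}\oplus N_{S_1-s-u}\to G\to N_{W_-}[1].$$

There is a natural map $G\to U$ that extends the maps from the two summands. The map $N_{W_+}\to U$ also factors through $G$. Indeed, $W_+\ge W_-$, and the sublevel sets of $W_+$ retract into $|\tau|\le1$. Hence
$$r(A_{W_+})\le r(A_{S_0-s}+A_{S_1-s-u})+r(H^{\rm odd}N_{W_-}).$$
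The last term tends to zero by Lemma 5.2(i). That lemma and (6.4) now give
$$\liminf\delta(A_{S_0-s},A_{S_1-s-u})\ge\int_{\Gamma_0}(\bar h-u)_+\,\mu-2\eta V .$$
Insert this estimate, and its counterpart for the reversed path, in (6.1). Apply Fatou's lemma, divide by $\kappa$, and let $\kappa\to\infty$. ∎

For a geodesic, we may let $\eta\to0$. Lemma 6.1 and (6.3) then show that $d_{\mathcal Y}(\iota\Gamma_0,\iota\Gamma_1)$ equals its length. The same holds for every subsegment.

For an arbitrary smooth path, apply Lemma 6.1 to the subpath on $[t,t+\tau]$, reparametrized by $[0,1]$. There $\bar h=\tau h_t+O(\tau^2)$, and we may take $\eta=O(\tau^2)$. Together with (6.3), this gives
$$d_{\mathcal Y}(\iota\Gamma_t,\iota\Gamma_{t+\tau})=\tau\|h_t\|+o(\tau).$$
So $\iota$ preserves lengths. This completes the proof of Theorem 1. ∎
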